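# Dynamic Constant-Approximate Multicommodity Flows with $n^{\epsilon}$ Worst-Case Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study multicommodity flow in an undirected $n$-vertex graph with unit capacities, when both edges and demand pairs are inserted and deleted. For every constant $\epsilon>0$ we give two algorithms with $O(n^\epsilon)$ worst-case update time, for any polynomial number of pairs and for routes of any length.

The first is deterministic. Whenever the pairs can be routed with congestion $1$, it maintains a routing with constant congestion $2^{\mathrm{poly}(1/\epsilon)}$. Previous techniques with sublinear update time lose at least a logarithmic factor. The second is randomized and handles edge costs. It maintains a routing of cost at most $2^{\mathrm{poly}(1/\epsilon)}$ times the optimum, with polylogarithmic congestion. Haeupler, Long and Saranurak proposed dynamic min-cost multicommodity flow as the next goal after their dynamic distance oracle.

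Both results rest on new flow emulators that use $n^\epsilon$ steps and avoid the $n^\epsilon$ congestion loss of known low-step emulators.

## 1 Introduction

In the *dynamic multicommodity flow* problem we are given an undirected multigraph $G$ with $n$ vertices and unit edge capacities. We are also given a multiset $\mathcal D$ of *demand pairs*, each asking for one unit of flow between two distinct vertices. An update inserts or deletes one edge or one pair. The goal is to maintain a fractional routing $f$ of small *congestion* $\max_e f(e)$. If the edges have lengths $\ell$, we also want small *cost* $\sum_e\ell(e)f(e)$.

The instance always has size at most $N=\mathrm{poly}(n)$, and lengths are polynomially bounded positive integers. A route may have $\Omega(n)$ edges, so routings are represented implicitly.

Two special cases admit constant approximations with $n^\epsilon$ overhead. One is the static problem, by Haeupler, Hershkowitz, Li, Roeyskoe and Saranurak [HHL+24]. The other is the dynamic distance problem, by Haeupler, Long and Saranurak [HLS24]. For dynamic flows, two obstacles remained.

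**Congestion.** Fast dynamic algorithms for flows of unrestricted value replace the graph by trees or tree-like graphs. This gives approximation $n^{o(1)}$ in $n^{o(1)}$ time [GRST21, BCK+24]. For cut problems it also gives $\tilde O(\log n)$ in $\tilde O(n^{2/3})$ time [CGH+20], and polylogarithmic approximation in $n^\epsilon$ time [GHK+26]. See [GKP+26] for the partially dynamic single-commodity case. Any method that certifies congestion by cuts loses the flow-cut gap $\Omega(\log n)$ [LR99].

**Open Question 1.1.** Can a routing with constant-approximate congestion be maintained in sublinear update time?

**Costs.** The structures above ignore lengths, while distance oracles ignore capacities. The static low-step emulators of [HHL+24] capture both, with a loss of $n^\epsilon$ in congestion. The future work section of [HLS24] asks for dynamic low-step emulators of unit-capacity graphs, with the following question as the motivation.

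**Open Question 1.2.** Can an approximately min-cost multicommodity flow be maintained in $n^\epsilon$ update time?

**Our Results.** We answer the first question positively. We answer the second with polylogarithmic congestion.

To cover infeasible instances, define the *deficiency* $\mathrm{def}_x$. It is $|\mathcal D|$ minus the largest total demand that can be routed with congestion $1$ on paths of length at most $x$. Thus $\mathcal D$ is feasible exactly when $\mathrm{def}_\infty=0$.

**Theorem 1.3.** *For every constant $\epsilon>0$ there are $\lambda=2^{\mathrm{poly}(1/\epsilon)}$ and a deterministic algorithm that maintains a routing of all but at most $\lambda\cdot\mathrm{def}_\infty$ pairs with congestion $\lambda$. The initialization time is $O(Nn^\epsilon)$ and the worst-case update time is $O(n^\epsilon)$.*

**Theorem 1.4.** *For every constant $\epsilon>0$ there are $\lambda=2^{\mathrm{poly}(1/\epsilon)}$ and a randomized algorithm, with the same time bounds, that maintains a routing with congestion $(\log n)^{O(1/\epsilon)}$. Against an oblivious adversary, the following hold after each update with high probability.*

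1. *For every $x\ge1$, all but at most $\lambda\cdot\mathrm{def}_x$ pairs are routed on paths of length at most $\lambda x$.*
2. *If $\mathcal D$ is feasible, every pair is routed, and the cost is at most $\lambda$ times the minimum cost of a routing with congestion $1$.*

In both theorems the unrouted pairs are listed explicitly. Each routed pair has an explicit list of short paths in an auxiliary graph, and these paths determine its flow in $G$.

| | Congestion or cut factor | Cost factor | Update time | Deterministic? |
|---|---|---|---|---|
| [GRST21, BCK+24] | $n^{o(1)}$ | no costs | $n^{o(1)}$ | yes |
| [CGH+20] | $\tilde O(\log n)$ | no costs | $\tilde O(n^{2/3})$ | no |
| [GHK+26] | $\mathrm{polylog}\,n$ | no costs | $n^\epsilon$ amortized | no |
| [HLS24] | no capacities | $O(1)$ | $n^\epsilon$ worst-case | yes |
| **Theorem 1.3** | $O(1)$ | no costs | $n^\epsilon$ worst-case | yes |
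| **Theorem 1.4** | $\mathrm{polylog}\,n$ | $O(1)$ | $n^\epsilon$ worst-case | no |

*Table 1: Comparison for constant $\epsilon$. The results of [BCK+24, CGH+20, GHK+26] allow general capacities, and ours do not.*

The guarantee has to be stated in terms of the unrouted demand. Take the pairs to be the ones of an $n\times n$ Boolean matrix, and join chosen rows and columns to a common center. Some flow can be routed exactly when the chosen submatrix is nonzero. Under the OMv conjecture [HKNS15], approximating the *routed* demand within any factor therefore needs $n^{1-o(1)}$ update time.

### 1.1 Our Techniques

**Cell Decomposition.** We partition a graph into cells with few boundary edges and connect each boundary edge to a hub for its cell. Averaged over polylogarithmically many partitions, these connections have *constant* congestion (Theorem 4.1). Averaging by multiplicative weights follows [Räc08, Mad10], and the trimming step follows [SW19]. The new ingredient is a way of counting boundary edges under which region growing [LR99, Sey95] loses only a constant.

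**Emulators with Constant Congestion.** We maintain a hierarchy of cell decompositions, using a local flow algorithm in the spirit of [OZ14]. It shortens every flow to $n^{O(\epsilon)}$ steps at a constant loss in congestion (Theorem 5.1).

**Emulators with Constant Stretch.** We sample landmarks, as in [UY91], and connect them only inside balls that grow slowly (Theorem 6.1). That few scales can have fast growth is a familiar idea from metric embeddings [FRT04]. Our bound on failed connections is related to the potential arguments for length-constrained expander decomposition [HRG22].

We use the distance oracle and the distance sparsifier of [HLS24] as black boxes.

### 1.2 Applications and Future Work

**Corollary 1.5 (Concurrent flow).** *Let the pairs have demand values in $(0,1]$, and let $\mathrm{OPT}$ be the minimum congestion of routing them. Against an oblivious adversary, a $2^{\mathrm{poly}(1/\epsilon)}$-approximation of $\max\{1,\mathrm{OPT}\}$ can be maintained with high probability in $O(n^\epsilon)$ worst-case update time.*

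**Corollary 1.6 (Flow sparsifiers).** *A unit-capacity graph whose terminals have total degree $k$ has a flow sparsifier of quality $2^{\mathrm{poly}(1/\epsilon)}$ with $O(kn^\epsilon)$ edges, computable in polynomial time.*

For $n=\mathrm{poly}(k)$, Corollary 1.6 improves the size $k^{O(\log\log k)}$ of Chuzhoy's constant-quality sparsifiers [Chu12].

**Future Work.** We do not obtain constant cost and constant congestion simultaneously. It is also open to derandomize Theorem 1.4 and to support large capacity changes in a single update.

**Organization.** Section 2 is an overview and Section 3 has preliminaries. Sections 4 and 5 build the first emulator, and Section 6 builds the second. Section 7 proves the main theorems, and Section 8 proves the corollaries.

## 2 Overview

If every route had $n^\epsilon$ edges, we could route new and damaged pairs by multiplicative weights, paying one oracle update per edge of a route. So the task is to add shortcuts that make all routes short and that can be simulated in $G$ at the same time.

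**Constant congestion.** By duality, it suffices to find, for any given edge weights, shortcuts whose total weighted length is comparable to the total weight. Consider a region of weight $M$ with $b$ boundary edges. We can afford a path of weight $r=\theta M/b$ for each boundary edge, where $\theta$ is a large constant. If most of the region is robustly connected within distance $r$, it becomes a cell. Otherwise we cut it into parts of diameter $r$.

Cutting may multiply the boundary by $\log n$, which the recursion cannot afford. However, the extra edges border only tiny parts. We therefore count each boundary edge with the factor $(\text{weight of its part})^\delta$. By this count the boundary barely grows. Returning to the true count loses $n^{O(\delta)}$ once, and that loss affects the running time but not the congestion.

**Constant stretch.** Now shortcuts must be short in both weight and length. Consider a segment of a route. If the ball around it grows slowly, we can afford a hub for that ball, and the segment becomes two links. Otherwise we split the segment into constantly many pieces, whose balls are smaller by a factor $\log n$. This ends with $n^{o(1)}$ pieces.

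Each link is used only by routes through one edge, its owner. When a link is destroyed we mark its owner. Routes then remain short between marked edges, so we repeat the construction locally on the marked edges.

## 3 Preliminaries

### 3.1 Notation and Global Parameters

We assume that $\epsilon$ is a small constant and $n$ is large. We prove time bounds $n^{O(\epsilon)}$, and the theorems follow by rescaling $\epsilon$. Fix
$$t=\lceil1/\epsilon\rceil,\qquad \delta=\epsilon^2,\qquad q=\lceil n^\delta\rceil .$$
The notation $O_\epsilon(\cdot)$ hides factors $2^{\mathrm{poly}(1/\epsilon)}$. The exponent in $\mathrm{polylog}\,n$ may depend on $\epsilon$, but the constants in $n^{O(\cdot)}$ do not.

A *trail* is a walk without repeated edges. The diameter of a vertex set is measured in the whole graph. Maximum flows are computed deterministically in almost-linear time [BCK+23].

### 3.2 The Online-Batch Dynamic Setting

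An online-batch algorithm is initialized at time $0$. It then receives a batch of updates at each of the times $1,\dots,t$.

**Lemma 3.1** ([NSW17, JS21]; see [HLS24, Section 12.3]). *Suppose an online-batch algorithm takes time $N\tau$ to initialize and $|\pi|\tau$ for each batch $\pi$. Then single updates can be processed in worst-case time $O(4^tN^{1/t}\tau)$, after $O(2^tN\tau)$ initialization. The resulting algorithm keeps $O(2^t)$ instances and always designates one that is up to date.*

We apply this with the pairs viewed as edges of a second kind.

### 3.3 Distance Tools

**Theorem 3.2** ([HLS24, Theorems 12.1 and 13.1]). *Consider a fully dynamic graph with polynomially bounded positive integer lengths and a fully dynamic terminal set $Z$. There is a deterministic structure, with $n^{O(\delta)}$ initialization time per edge and $n^{O(\delta)}$ worst-case update time, that does the following.*

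- *It returns $O_\epsilon(1)$-approximate distances in time $n^{O(\delta)}$, and $O_\epsilon(1)$-approximate shortest simple paths $P$ in time $|P|n^{O(\delta)}$.*
- *It designates a graph of size $|Z|n^{O(\delta)}$ that preserves the distances in $Z$ up to a factor $O_\epsilon(1)$.*

**Lemma 3.3** ([ABCP98]). *Given a graph of size $m$ with lengths and a radius $a$, one can compute in time $mn^{O(\delta)}$ clusters of diameter $O(a/\delta)$ and total size $mn^{O(\delta)}$. Every ball of radius $a$ lies in a specified cluster.*

Our algorithms temporarily assign weights $y(e)\ge0$ to some edges, and reset them to $0$ afterwards. We write $w(e)=1+y(e)$. We let $d_{r,R}$ be the shortest path metric with edge lengths $w(e)/r+\ell(e)/R$.

**Corollary 3.4.** *There are $\alpha,\beta=O_\epsilon(1)$ such that the following queries can be supported with $n^{O(\delta)}$ time per edge update or weight change.*

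- ***Path query.*** *Given two vertices and budgets for $y(P)$, $|P|$ and $\ell(P)$, either certify that no path $P$ between them meets the budgets, or return a simple path $P$ that meets them up to a factor $\alpha$. The time is $(1+|P|)n^{O(\delta)}$.*
- ***Cover query.*** *Given $Z$, a metric $d_{r,R}$ and a radius $a$, return for each $v\in Z$ a set $N_a(v)\subseteq Z$ of diameter at most $\beta a$ that contains $\mathrm{Ball}(v,a)\cap Z$. The time, and the total size of the distinct sets, is $|Z|n^{O(\delta)}$.*

*Proof.* Run Theorem 3.2 on the lengths $y(e)+a_1+a_2\ell(e)$, scaled and rounded, for all powers of two $a_1,a_2$ in a polynomial range. Each positive combination of the three measures that we need is proportional to one of these, up to a constant factor. A path query uses the combination that divides each measure by its budget. A cover query makes $Z$ the terminal set and applies Lemma 3.3 to the designated graph. ∎

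### 3.4 Hubs

Hubs implement routing through a random intermediate vertex [VB81]. Their pruning rule is similar to that of the routers in [HLS24].

A *hub* over a graph $K$ is a new vertex together with $\sigma\le n^{O(1)}$ *tokens*. The tokens are indexed by $\mathbb Z_\sigma$ and placed on vertices of $K$. Fix $c=O(1/\delta)$ with $q^c\ge10\sigma$.

The hub has a layered digraph with *nodes* $(i,x)$ for $0\le i\le c$ and $x\in\mathbb Z_\sigma$. Its *arcs* are $(i,x)\to(i+1,x+aq^i)$ for $0\le a<q$. An arc may be given a simple path in $K$ between its two tokens.

An arc is *lost* if it has no path, if an edge of its path is deleted, or if its head is bad. A node turns *bad* if more than $q/(10c(t+1))$ of its outgoing arcs are lost during the construction, or during any one batch. Token $x$ is bad if $(0,x)$ is bad, and *good* otherwise.

Let $f_x(e)$ be the expected number of arcs whose path contains $e$ on a uniformly random walk from $(0,x)$.

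**Lemma 3.5.** *There is $A=O_\epsilon(1)$ such that the following hold.*

1. *Suppose $d$ arcs get no path in the construction, or $d$ arcs lose an edge in one batch. Then at most $Ad/q$ tokens turn bad, and they are found in time $O_\epsilon(d)$.*
2. *Any two good tokens $x,x'$ can exchange one unit of flow with edge loads at most $2(f_x+f_{x'})$. Each flow path consists of $2c$ surviving arc paths.*
3. *$\sum_xf_x(e)$ is $1/q$ times the number of arc paths through $e$.*

*Proof.* All in-degrees outside layer $0$ are $q$. So the numbers $b_i$ of newly bad nodes in layer $i$ satisfy $b_c=0$ and $b_i\le10c(t+1)(d/q+b_{i+1})$. This gives (1). Regularity also gives (3).

A node that is not bad has lost at most a $1/(10c)$ fraction of its outgoing arcs. Hence the walk from a good token avoids lost arcs with probability at least $0.9$. The unrestricted walk ends at each node of layer $c$ with probability at least $0.9/\sigma$. So the surviving walks from $x$ and $x'$ have end distributions that share mass at least $0.7$. Join the shared parts and rescale to get (2). ∎

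### 3.5 Flow Emulators

**Definition 3.6.** A *$(\gamma,s,h)$-emulator* of $G$ with *grain* $g$ is a multigraph $H$ that contains $V(G)$, has all capacities $1/g$, and satisfies the following.

- **(E1)** Every feasible flow in $H$ between vertices of $G$ can be rerouted in $G$ with congestion $\gamma$, without making any path longer.
- **(E2)** Every feasible flow in $G$ can be rerouted in $H$ with at most $\gamma/g$ flow per edge. Each path is replaced by paths with at most $h$ edges and at most $s$ times its length.

If $s=\infty$, all conditions on lengths are dropped. An online-batch algorithm maintains $H$ *efficiently* if $g,h\le n^{O(\epsilon)}$, initialization takes time $Nn^{O(\epsilon)}$, and a batch $\pi$ takes time $|\pi|n^{O(\epsilon)}$, including listing the changes to $H$.

## 4 Cell Decomposition

Let $J$ be a graph with a multiset of *ports* on its vertices. The *ports of a set* $W$ are the ports on its vertices, together with the ends in $W$ of the edges leaving $W$. Let $b(W)$ be their number. Let $\mathrm{vol}(W)$ count the ports of $J$ and all edge ends at $W$. For an integer $\kappa$, call $J$ *$\kappa$-exposed* if $1\le\mathrm{vol}(W)\le\kappa\, b(W)$ for every nonempty $W$.

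A *cell decomposition* partitions $V(J)$ into *cells*. Each cell has a hub over $J$ and an integer $p\le\kappa$. Each port of the cell has $p$ paths to good tokens, and each token ends at most one such path. The *link* of the port is a new edge from its vertex to the hub. The link *dies* if more than $p/(2t)$ of its paths lose an edge or their good token in one batch.

Give each port path weight $1/p$ and each arc path weight $1/(pq)$. Let $\mathrm{load}(e)$ be the total weight of the paths through $e$, over all cells.

**Theorem 4.1.** *Let $J$ be $\kappa$-exposed with $k$ ports. In time $\kappa\,\mathrm{vol}(J)n^{O(\delta)}$ one can deterministically compute $\rho=\mathrm{polylog}\,n$ cell decompositions. In each, the cells have $kn^{O(\delta)}$ ports in total. The average load of every edge is $O_\epsilon(1)$.*

The load controls both the damage caused by deletions and the cost of simulating links.

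**Lemma 4.2.** *Deleting edges of total load $x$ in one batch kills $O_\epsilon(x)$ links, which are found in time $O_\epsilon(\kappa qx)$. Moreover, each link $z$ has a fixed* footprint *$a_z:E(J)\to\mathbb R_{\ge0}$, with $\sum_za_z\le4\,\mathrm{load}$. One unit of flow through a hub on live links $z,z'$ can be rerouted on surviving edges with loads at most $a_z+a_{z'}$.*

*Proof.* Suppose a cell contributes $x'$ to the deleted load. By Lemma 3.5, at most $(1+A)px'$ of its port paths lose an edge or their token. This gives the first claim.

Let $a_z$ be $2/p$ times the sum of $\mathbf 1_P+2f_{x(P)}$ over the paths $P$ of $z$, where $x(P)$ is the token of $P$. A live link has at least $p/2$ surviving paths. Spread the flow evenly over them and apply parts (2) and (3) of Lemma 3.5. ∎

### 4.1 Region Growing with Constant Loss

**Lemma 4.3.** *Let a graph of size $m$ have edge lengths $\omega\ge1$ and vertex weights $\nu(v)\ge1+\sum_{e\ni v}\omega(e)$, of total $V\le n^{O(1)}$. Given $r$, one can partition it in time $mn^{O(\delta)}$ into parts $P$ of diameter at most $r$ with*
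$$\sum_P|\partial P|\,\nu(P)^\delta\le C_0V^{1+\delta}/r,\qquad C_0=O_\epsilon(1).$$

*Proof.* Let $\beta_0=O(1/\delta)$ be the diameter factor in Lemma 3.3. Put $r_i=r/(\beta_0+2)^i$ and $V_i=2^{1-2^i}V$. We remove parts in phases $i=0,1,\dots$. The invariant is that, at the start of phase $i$, every set of remaining vertices of diameter at most $r_i$ has weight at most $V_i$.

In phase $i$, compute a cover of the original graph with radius $r_{i+1}$, and scan its clusters. If the remaining vertices of a cluster weigh more than $V_{i+1}$, grow a ball around them in the remaining graph.

Let $F(x)$ be the weight of these seed vertices plus the edge length within distance $x$ of them, counting edges fractionally. The derivative $F'(x)$ is at least the number of edges leaving the ball. Also $V_{i+1}<F(x)\le2\nu(\text{ball})\le2V$, and $\ln(2V/V_{i+1})<2^{i+1}$. So at some radius $x\le r_{i+1}$, at most $2^{i+2}\nu(\text{ball})/r_{i+1}$ edges leave the ball. Remove the first such ball as a part, and charge the search to its edges.

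The part has diameter at most $(\beta_0+2)r_{i+1}=r_i$. After the scan, every cluster has remaining weight at most $V_{i+1}$, which gives the next invariant. No vertex remains once $V_{i+1}<1$.

Phase $i$ cuts at most $2^{i+2}V/r_{i+1}$ edges. By the invariant, each of them joins two parts of weight at most $V_i$. So we may take
$$C_0=\sum_{i\ge0}2^{i+3}(\beta_0+2)^{i+1}2^{\delta(1-2^i)}=O_\epsilon(1).\qquad∎$$

### 4.2 One Decomposition

**Lemma 4.4.** *Let $J$ be as in Theorem 4.1, with polynomially bounded positive integer edge weights $\mu$. Let $\mu(v)$ be the number of ports at $v$ plus $\sum_{e\ni v}\mu(e)$, and let $\mu(J)=\sum_v\mu(v)$. In time $\kappa\,\mathrm{vol}(J)n^{O(\delta)}$ one can compute a cell decomposition with at most $2k\,\mu(J)^{2\delta}$ ports such that*
$$\sum_e\mu(e)\,\mathrm{load}(e)=O_\epsilon(\mu(J)),\qquad \max_e\mathrm{load}(e)=O_\epsilon(\log^2n).$$

*Proof.* Choose $\eta=2^{-O(1/\delta)}$ with $4(3\eta)^{2\delta}\le1$. Put
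$$z=\lceil2/\eta\rceil,\qquad \eta_1=\eta/(2cA),\qquad \theta=16C_0/(\delta\eta_1).$$

**The Algorithm.** We process sets $W$ recursively, starting from $V(J)$. Write
$$M=\mu(W),\quad b=b(W),\quad p=\lceil\mathrm{vol}(W)/b\rceil,\quad S=z\,\mathrm{vol}(W),\quad r=\theta M/b .$$
Create a hub over $J[W]$ with $\lfloor S\mu(v)/M\rfloor$ tokens on each $v\in W$.

Give the edges of $J[W]$ lengths $\omega=\mu$, and run Theorem 3.2 on them. For each arc in turn, the oracle either certifies that its tokens are more than $r$ apart, or returns a path of length at most $\alpha r$. In the second case, assign the path to the arc and multiply its edge lengths by $1+\zeta$, where $\zeta=1/(\alpha cz\theta pq)$.

There are at most $cqS\le czpqb$ arcs, so the total length grows by at most $M$. Hence each edge is used $O(\log n/\zeta)$ times. The arc paths therefore have load $O_\epsilon(\log n)$ on each edge. Their $\mu$-weighted load is at most $\alpha cz\theta M$.

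*Case 1: at most $\eta S$ tokens are bad.* Compute an integral maximum flow in $J[W]$. Each port of $W$ supplies $p$ units, each edge has capacity $p$, and each good token absorbs one unit. Let $W'$ be the source side of a minimum cut.

The edges from $W'$ to $W\setminus W'$ are saturated in that direction. The ports of $W$ outside $W'$ send their whole supply. So the flow gives every port of $W\setminus W'$ its $p$ paths, with load at most $1$. Make $W\setminus W'$ a cell and recurse on $W'$.

The cut has capacity at most $pb$, so $b(W\setminus W')\le b$ and $b(W')\le2b$. Also $W'$ holds at most $pb\le\eta S$ good tokens. Adding the bad tokens and the rounding error $|W|\le\eta S$ gives $\mu(W')\le3\eta M$.

*Case 2: more than $\eta S$ tokens are bad.* Discard the hub. Apply Lemma 4.3 to $J[W]$ with the final lengths $\omega$ and weights $\nu(v)=\mu(v)+\sum_{e\ni v}\omega(e)$, whose total is at most $4M$. Recurse on every part.

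By Lemma 3.5, more than $\eta Sq/A$ arcs have no path. No such arc has both tokens in one part, and each token belongs to at most $2cq$ arcs. So at least $\eta_1S$ tokens lie outside any given part $P$, and $\mu(P)\le(1-\eta_1)M$. Moreover,
$$\sum_Pb(P)\mu(P)^\delta\le bM^\delta+C_0(4M)^{1+\delta}/r\le(1+\delta\eta_1)\,bM^\delta .$$

**The Number of Ports.** We show by induction that the cells inside $W$ have at most $2bM^{2\delta}$ ports. In Case 1 they have at most $b+4b(3\eta M)^{2\delta}\le2bM^{2\delta}$. In Case 2 they have at most
$$\sum_P2b(P)\mu(P)^{2\delta}\le2(1-\eta_1)^\delta(1+\delta\eta_1)\,bM^{2\delta}\le2bM^{2\delta}.$$

**The Load.** Only Case 1 contributes. Its cell has weight at least $M/2$, and cells are disjoint. So the weighted loads sum to $O_\epsilon(\mu(J))$. Each edge is involved in $O(\log n)$ instances of Case 1, which bounds the maximum load.

**The Running Time.** The recursion has depth $O_\epsilon(\log n)$. Each edge of $J[W]$ lies on $O_\epsilon(\kappa q\log n)$ paths. So processing $W$ takes time $\kappa\,\mathrm{vol}(W)n^{O(\delta)}$. ∎

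### 4.3 Proof of Theorem 4.1

Let $X=O_\epsilon(\log^2n)$ bound the load in Lemma 4.4, and put $\rho=\lceil X\log n\rceil$. Start with $u(e)=1$ for all edges. In each of $\rho$ rounds, apply Lemma 4.4 with $\mu(e)=\lceil\mathrm{vol}(J)u(e)/\|u\|_1\rceil$. Then multiply $u(e)$ by $1+\mathrm{load}(e)/X$.

Since $\mu(J)=O(\mathrm{vol}(J))$, each round multiplies $\|u\|_1$ by at most $1+O_\epsilon(1)/X$. Also $1+a\ge2^a$ for $a\in[0,1]$. So the total load of an edge over all rounds is $O(X\log n)+O_\epsilon(\rho)=O_\epsilon(\rho)$. ∎

## 5 Dynamic Emulators with Constant Congestion

**Theorem 5.1.** *There is a deterministic algorithm that efficiently maintains an $(O_\epsilon(1),\infty,n^{O(\epsilon)})$-emulator.*

Put $\kappa=\lceil n^\epsilon\rceil$. We first describe a single *run*, which uses one of the $\rho$ decompositions whenever it calls Theorem 4.1. The emulator will combine all possible runs.

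A run creates two kinds of *virtual edges*: links and shortcuts. A *shortcut* stands for one path of older edges. Its footprint is that path, and it dies when an edge of the path is deleted or dies.

### 5.1 One Level

A level takes a dynamic graph $K$ and maintains a smaller graph $K^+$. Each edge of $K$ consists of two *half-edges*. When an edge is deleted, its half-edges remain as *stubs*. Some half-edges, including all stubs, are *ports*. We keep three invariants.

1. Each edge is either *inner*, with no port, or *outer*, with two ports.
2. The vertices that have half-edges are partitioned into *bodies*, and each inner edge lies within a body. Each body has a hub, its *root*. Each port has a *tie*, which is a live virtual edge from its vertex to the root.
3. The half-edges are partitioned into *chains* of at most $\kappa$ half-edges. A chain ends with a port. Each earlier half-edge belongs to an inner edge that leads to the vertex of the next half-edge.

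When a half-edge becomes a port, we split its chain after it. For each outer edge between different bodies, $K^+$ has a shortcut between their roots, along the edge and its two ties.

Take any set $U$ of vertices that have half-edges, and suppose no inner edge leaves $U$. Then $U$, with its inner edges and ports, is $\kappa$-exposed. Indeed, each chain that meets a set $W\subseteq U$ contains a port of $W$.

**Lemma 5.2.** *A level on $m$ edges can be initialized in time $m\kappa n^{O(\delta)}$, with $|E(K^+)|\le n^{O(\delta)}m/\kappa$. A batch of $d$ updates takes time $d\kappa^{O(1)}n^{O(\delta)}$ and changes $dn^{O(\delta)}$ virtual edges, including those of $K^+$.*

*Proof.*

**Initialization.** In each component, take a closed walk that traverses every edge once in each direction. It lists all half-edges.

If the component has fewer than $\kappa$ half-edges, append a stub to the list. Make the component a body with one chain, tied to a hub with a single token at the stub.

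Otherwise make every $\kappa$-th half-edge and the last half-edge ports, along with their partners. This creates $O(m/\kappa)$ ports in total. Apply Theorem 4.1 to these components. Cells become bodies, edges between cells become outer, and links become ties.

**The Update.** Propagate the deletions through the virtual edges of the level, in order of creation. These edges were created in $O(t)$ groups, each with polylogarithmic load. By Lemma 4.2, at most $d\,\mathrm{polylog}\,n$ of them die. Inserted edges are outer. Call a port *loose* if it has no live tie. There are $k\le d\,\mathrm{polylog}\,n$ loose ports.

Consider the network in which each loose port supplies one unit, inner edges and ties have capacity one, and the roots are sinks. Compute an integral maximum flow. Let $U$ be the set of vertices reachable from unused supply in the residual graph. All inner edges and ties leaving $U$ are saturated, so there are at most $k$ of them.

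Make the inner edges leaving $U$ outer. The flow now gives edge-disjoint paths to the roots from all new ports and all loose ports outside $U$. Tie these ports by shortcuts along those paths.

The set $U$ has at most $2k$ ports, so $\mathrm{vol}(U)\le2\kappa k$. Remove it from the old bodies, apply Theorem 4.1 to it, and form new bodies as at initialization. Replaced ties remain as virtual edges until they die. Finally, update $K^+$ at the $kn^{O(\delta)}$ ports whose edge or tie has changed.

**Computing the Flow Locally.** View each half-edge other than a loose port as a unit arc. It leads to the other end of its inner edge, or along its tie. Initially *open* the $k$ chains that end in loose ports. The unopened chains are arc-disjoint paths to sinks. Repeat the following steps.

1. Compute a maximum flow on the open arcs.
2. At every vertex that has supply or touches an open arc, treat each unopened half-edge as a direct *exit* to a sink. Augment to a maximum flow. The exits at a vertex are represented by a single arc of the appropriate capacity.
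3. If no exit is used, stop. Otherwise open the chains of the used exits.

The network of Step 2 is a relaxation of the true network. So if it uses $x$ exits, the flow of Step 1 is within $x$ of the true maximum. The used exits lie on at least $x/\kappa$ chains. Continuing one unit along each of these chains shows that the next Step 1 gains at least $x/\kappa$.

The gap to the true maximum thus shrinks by a factor $1-1/\kappa$ per iteration, and there are $O(\kappa\log n)$ iterations. Each opens at most $k$ chains. At the end, no vertex reachable from unused supply has an exit, so the local residual search finds $U$. ∎

### 5.2 Proof of Theorem 5.1

**The Hierarchy.** Put $K_0=G$ and $K_{i+1}=K_i^+$. Let $m_i$ be the number of edges of $K_i$ when level $i$ was last initialized. If level $i$ receives a nonempty batch of at least $m_i/\kappa$ updates, rebuild it and all higher levels, discarding their old virtual edges.

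By Lemma 5.2, $K_{i+1}$ always has at most $n^{O(\delta)}m_i/\kappa\le m_i/\sqrt\kappa$ edges. So $K_L$ is always empty for some $L=O(1/\epsilon)$. A batch $\pi$ reaches level $i$ as at most $|\pi|n^{O(\delta i)}$ updates. A rebuild costs $\kappa^{O(1)}$ times the size of the batch that triggers it. Hence the time per batch is $|\pi|n^{O(\epsilon)}$.

A run calls Theorem 4.1 at most once for each time and level. So there are $g=\rho^{(t+1)L}=\mathrm{polylog}\,n$ runs, and we execute them all. The emulator $H$ contains, for each run, a copy of $E(G)$ and the live virtual edges of that run, all with capacity $1/g$. Different runs share only the vertices of $G$.

**Property (E1).** Within a run, unfold the virtual edges in reverse order of creation. When we reach the links of a hub, all its other edges are already unfolded, so Lemma 4.2 applies.

Fix an edge $e$ of $G$. Put $A_e=1$, and $A_{e'}=0$ for the other edges $e'$ of $G$. For a virtual edge $z$, put $A_z=\sum_{z'}a_z(z')A_{z'}$. Let $\Phi$ be the sum of $A_z$ over all real and virtual edges created so far. A flow with at most one unit per edge unfolds to at most $\Phi$ units on $e$.

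Choose the run uniformly at random. A group of edge-disjoint shortcuts at most doubles $\Phi$. Conditioned on the past, a call to Theorem 4.1 multiplies $\Phi$ by $O_\epsilon(1)$ in expectation. There are $O(tL)$ such steps, so $\mathbb E[\Phi]=O_\epsilon(1)$.

A feasible flow in $H$ splits at the vertices of $G$ into one flow per run, each with at most $1/g$ per edge. Together they unfold to at most $\mathbb E[\Phi]$ units on $e$.

**Property (E2).** Take a flow with congestion $1$ in $K=K_i$, in any run. Keep its paths that have at most $2\kappa$ edges. For a longer path, connect each end to the root of its body as follows.

- If one of the first $\kappa$ edges from that end is outer, walk to the first such edge and take the tie of its near port.
- Otherwise, divert a $1/\kappa$ fraction of the flow at each of the first $\kappa$ half-edges traversed. The diverted flow follows the rest of that half-edge's chain, and then the tie.

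A chain has at most $\kappa$ entry points. So it receives at most one unit of diverted flow.

The outer edges of the path define a walk in $K^+$ between the two roots. These walks have congestion $1$, and we handle them recursively. The final flow has congestion $O(1)$ and $O(\kappa L)$ edges per path. Sending a $1/g$ fraction through each run proves (E2). ∎

## 6 Dynamic Emulators with Constant Stretch

**Theorem 6.1.** *There is a randomized algorithm that efficiently maintains a $((\log n)^{O(1/\epsilon)},\,O_\epsilon(1),\,n^{O(\epsilon)})$-emulator, in the following sense. Property (E1) always holds. For a fixed update sequence, time, and flow with polynomially many paths, (E2) holds with high probability.*

Let $\Lambda$ be a power of two in $[\log n,2\log n)$.

### 6.1 Covering Balls of Slow Growth

**Lemma 6.2.** *There is a power of two $B=O_\epsilon(1)$ with the following property. Given $Z$ and a metric $d_{r,R}$, call $u\in Z$* tame *if*
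$$|\mathrm{Ball}(u,B)\cap Z|\le\Lambda\,|\mathrm{Ball}(u,3)\cap Z|.$$
*In time $|Z|n^{O(\delta)}$ one can find clusters in $Z$ of diameter at most $B$, with each vertex in $O(\log^2n)$ clusters. For every tame $u$, some cluster contains $\mathrm{Ball}(u,3)\cap Z$.*

*Proof.* Put $a=3\beta+6$ and $a'=2\beta a+3\beta$, and take $B\ge3+3\beta+\beta a'$. Do the following separately for each power of two $V\le|Z|$.

Scan the distinct sets $N_3(\cdot)$. While a set has at least $V$ unused vertices, take $V$ of them as a *core*. Pick a vertex $v$ in each core, and output $N_a(v)$ if $|N_{a'}(v)|\le2\Lambda V$.

Suppose several output clusters share a vertex, and $N_a(v)$ is one of them. Then their disjoint cores all lie in $N_{a'}(v)$. So there are at most $2\Lambda$ such clusters for each $V$.

Now let $u$ be tame, and choose $V$ with $V\le|\mathrm{Ball}(u,3)\cap Z|<2V$. This ball meets some core, whose chosen vertex $v$ is within distance $3+3\beta$ of $u$. Then $N_a(v)$ contains $\mathrm{Ball}(u,3)\cap Z$. It is output because $N_{a'}(v)\subseteq\mathrm{Ball}(u,B)$. ∎

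### 6.2 One Layer

Call a trail *$(T,h)$-dense* if every $h$ consecutive edges of it include an edge of $T$.

**Lemma 6.3.** *There is $\rho=n^{O(\delta)}$ with the following property. Let $K$ support the queries of Corollary 3.4, let $T\subseteq E(K)$, and let $1\le h\le n$. In time $h|T|n^{O(\delta)}$, a randomized algorithm builds hubs over $K$ and* links. *A link joins a hub to the vertex of a good token, and dies when the token turns bad. It has a length and is* owned *by an edge of $K$.*

1. *A flow between vertices of $K$ with at most $1/\rho$ on each live link can be moved off the links. This adds congestion $O_\epsilon(\log^7n)$ and makes no path longer.*
2. *A batch of $d$ deletions kills $dn^{O(\delta)}$ links, which are found in that time.*
3. *Fix a trail $P$ in $K$ of polynomially bounded length. With high probability, every $(T,h)$-dense subtrail $Q$ of $P$ has a random replacement trail with the same ends. The replacement consists of edges of $Q$ and links that they own. It has at most $hn^{O(\delta)}$ edges and length $O_\epsilon(\ell(Q))$, and it uses each link with probability $O_\epsilon(1/\rho)$.*

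*Proof.* Put $Y_0=h|T|$, $k=\lceil1/\delta\rceil$ and $B'=4kB$. A *scale* is a power of two $r\in[2\Lambda h,16Y_0]$. A *type* is a pair $(r,R)$ of a scale and a power of two $1\le R\le n^{O(1)}$. We choose the parameters $\xi$, $\rho$ and $\zeta$ below, in that order of dependence.

**The Algorithm.** Start with $y(e)=h$ on $T$ and $y(e)=0$ elsewhere. For each edge and scale $r$ there is an independent exponential threshold with rate $\theta_r=C\Lambda\log n/r$, where $C$ is a large constant. The threshold is drawn when $y(e)$ first becomes positive. The edge is an *$r$-landmark* once $y(e)$ exceeds it.

Perform $\rho$ rounds of the following steps.

1. Update the landmarks. If some scale $r$ has more than $20\theta_rY_0$ landmarks, abort and return no links. Let $Z$ be the set of endpoints of all landmarks. For every type, apply Lemma 6.2 to $Z$ and $d_{r,R}$.
2. For every type and each of its clusters, create a hub. It has a token $(e,v)$ at $v$ for each $r$-landmark $e$ and each endpoint $v$ of $e$ in the cluster. For each arc, make a path query with budgets $(B'r,B'r,B'R)$. If a path is returned, assign it to the arc and multiply $w$ by $1+\zeta$ along it.
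3. Give each good token $(e,v)$ a link of length $\lceil c\alpha B'R\rceil$, owned by $e$. For each bad token $(e,v)$, *penalize $e$ at scale $r$* by adding $\xi r$ to $y(e)$.

**Claim 6.4.** *For each type, Step 3 meets at most $n^{O(\delta)}Y_0/r$ bad tokens over all rounds, whatever $\xi$, $\rho$ and $\zeta$ are.*

*Proof.* Let $X=|V(K)|^{1/k}=n^{O(\delta)}$. Call a vertex *unstable* in a round if one of its balls of radius $iB$, for $1\le i\le2k$, loses at least a $1/(2X)$ fraction of its vertices during that round. Distances only grow. So each vertex is unstable in $n^{O(\delta)}$ rounds.

Suppose an arc between tokens at $u$ and $v$ gets no path. At the start of the round, $u$ and $v$ were within distance $B$. At that moment some odd $i<2k$ satisfied
$$|\mathrm{Ball}(u,(i+1)B)|\le X\,|\mathrm{Ball}(u,(i-1)B)|.$$
Both $\mathrm{Ball}(u,iB)$ and $\mathrm{Ball}(v,iB)$ contained the smaller of these two balls and lay inside the larger. After the round they are disjoint, because $d_{r,R}(u,v)>B'>2iB$. One of them has lost half of the smaller ball, so $u$ or $v$ is unstable.

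Each token belongs to at most $2cq$ arcs. By Lemma 3.5, a hub has at most $2cA$ bad tokens for each of its tokens at an unstable vertex. There are $O(Y_0\log^2n/r)$ landmarks of scale $r$ over all rounds, and each has $O(\log^2n)$ tokens of this type per round. The claim follows. ∎

**The Total Weight.** By Claim 6.4, we can fix $\xi=n^{-O(\delta)}$ so that all penalties sum to at most $Y_0$.

In one round, each of the $O(\log^2n)$ types has $O(Y_0\log^4n/r)$ tokens. Each arc path has $w$-weight $O_\epsilon(r)$. So Step 2 adds $O_\epsilon(\zeta\rho qY_0\log^6n)$ to $\sum_ey(e)$ over all rounds. Choose $1/\zeta=O_\epsilon(\rho q\log^6n)$ to make this at most $Y_0$. Then $\sum_ey(e)\le3Y_0$ throughout.

It follows that the arc paths have at most $Y_0/\zeta$ edges in total, which gives the running time. It also follows that each edge lies on $O(\log n/\zeta)$ arc paths. Properties (1) and (2) now follow from Lemma 3.5.

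**The Landmarks.** Fix an edge set $F$ and a scale $r$. Let $L$ be the number of $r$-landmarks in $F$. The algorithm learns only which thresholds have been passed. By memorylessness,
$$e^{\theta_ry(F)}\mathbf 1[L=0]\qquad\text{and}\qquad e^{L-2\theta_ry(F)},$$
observed at the start of each round, are supermartingales of expectation at most $1$.

Apply the maximal inequality to the second with $F=E(K)$. This shows that with high probability the algorithm does not abort.

Apply it to the first for every subtrail $F$ of $P$. With high probability, at the start of every round, each subtrail without an $r$-landmark has $y(F)\le r/(4\Lambda)$. A dense trail satisfies $|F|\le h+y(F)$. Hence:

$(\ast)$ *Every dense subtrail of $P$ without an $r$-landmark has $w$-weight at most $r/\Lambda$.*

Every dense trail also has $w$-weight at most $7Y_0$. Assume these events from now on. The replacement below is used only in the analysis.

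**The Replacement.** Let $w_j$ be the weights at the start of round $j$, and let $w_{\rho+1}$ be the final weights. We define a procedure $\mathrm{Shorten}(Q,J)$, first called with $J=\rho+1$.

Let $r_0$ be the least power of two that is at least $w_J(Q)$. If $r_0\le2\Lambda hq$, keep $Q$ as it is. It has at most $r_0$ edges.

Otherwise call a round *clean* if no edge of $Q$ is penalized in it at a scale of at least $r_0/q$. Each such penalty adds at least $\xi r_0/q$ to the weight of $Q$. So at most $q/\xi$ rounds before $J$ are not clean. Choose a uniformly random clean round $j\in[J/2,J)$. Use its weights, landmarks and set $Z$.

Now recursively process triples $(F,r,R)$, where $F$ is a nonempty subtrail with $w_j(F)\le r$ and $\ell(F)\le R$. Start from $Q$, $r_0$ and the least power of two $R\ge\ell(Q)$.

- If $r<r_0/q$, replace $F$ by $\mathrm{Shorten}(F,j)$.
- Otherwise, if $F$ has no $r$-landmark, process $(F,r/\Lambda,R)$. This is valid by $(\ast)$.
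- Otherwise keep the first and last $r$-landmarks $e,e'$ of $F$, which may coincide. Process the parts before $e$ and after $e'$ with parameters $(r/\Lambda,R)$, again by $(\ast)$.

In the last case there may be a nonempty part $F'$ strictly between $e$ and $e'$. It runs from an endpoint $u$ of $e$ to an endpoint $v$ of $e'$. Let $R'$ be the least power of two that is at least $\ell(F')$. Then $F'$ lies within distance $2$ of $u$ in $d_{r,R'}$.

- If $u$ is tame for $(r,R')$, then $(e,u)$ and $(e',v)$ are tokens of a common hub. Both have links, because the round is clean. Replace $F'$ by these two links, whose length is $O_\epsilon(\ell(F'))$.
- If $u$ is not tame, greedily *split* $F'$ at no more than $2B$ edges, which are kept. Do this so that each remaining part has weight at most $r/B$ and length at most $R'/B$. Process each part with parameters $(r/B,R'/B)$.

**The Number of Steps.** Give a triple $(F,r,R)$ the potential
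$$|\{z\in Z:\ d_{r,R}(z,F)\le B\}|.$$
The potential never increases from a triple to its children.

In a split, the parent's potential is at least $|\mathrm{Ball}(u,B)\cap Z|$, measured in $d_{r,R'}$. Since $d_{r/B,R'/B}=B\,d_{r,R'}$, each child's potential is at most $|\mathrm{Ball}(u,3)\cap Z|$. As $u\in Z$ is not tame, the parent's potential exceeds $\Lambda$, and it drops by a factor $\Lambda$.

Every other step divides $r$ by $\Lambda$. So the recursion on triples has depth $O(\log n/\log\Lambda)$ and branching at most $2B+3$. It has $n^{o(1)}$ nodes.

Each nested call of Shorten divides $r_0$ by at least $q/2$, so the nesting depth is $D=O(1/\delta)$. The replacement therefore has at most $n^{o(1)}\cdot2\Lambda hq=hn^{O(\delta)}$ edges. The parts replaced by links are disjoint, so its length is $O_\epsilon(\ell(Q))$.

Finally, put $\rho=\lceil2^{D+4}q/\xi\rceil$. We always have $J\ge\rho/2^D$, so each call chooses among at least $\rho/2^{D+2}$ clean rounds. An edge of $Q$ takes part in at most $D+1$ calls. A link is used only if one of the calls containing its owner picks the link's round, which has probability $O_\epsilon(1/\rho)$. The owner is then kept and not processed again, so no link is used twice. ∎

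### 6.3 Proof of Theorem 6.1

**The Layers.** Maintain graphs $K_0=G,K_1,\dots,K_{t+1}$, each with the structure of Corollary 3.4. The graph $K_{j+1}$ consists of $\rho$ copies of every edge of $K_j$, together with the live links of *layer $j$*. Layer $j$ is built at time $j$, and before that it has no links. The emulator is $K_{t+1}$, with grain $\rho^{t+1}$.

An edge of $K_0$ is *marked at time $i$* if it is inserted at time $i$. Initial edges are marked at time $0$. A copy in $K_{j+1}$ of an edge $e$ of $K_j$ is marked at time $i$ if $e$ is marked at time $i$, or if $e$ owns a link of layer $j$ that dies at time $i$.

Layer $j$ is obtained from Lemma 6.3 applied to $K_j$, with the set $T_j$ of edges marked at time $j$ and with parameter $h_j$. Here $h_0=1$, and $h_{j+1}=h_jn^{O(\delta)}$ exceeds the step bound of the lemma.

By Lemma 6.3(2), a batch $\pi$ deletes or marks $|\pi|n^{O(\delta t)}$ edges over all the graphs. Also $h_j$ and the grain are $n^{O(\delta t)}$. Since $\delta t=O(\epsilon)$, the algorithm is efficient.

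**Property (E1).** Apply Lemma 6.3(1) to each of the $t+1$ layers, from the top down.

**Property (E2).** Fix a time $i$ and a path $P_0$ of the given flow. We construct random trails $P_j$ in the current graphs $K_j$ with two properties:

- The trail $P_j$ is independent of the thresholds of layers $j$ and above.
- Every $h_j$ consecutive edges of $P_j$ include an edge marked at some time in $[j,i]$.

Both hold for $P_0$. For $j\le i$, cut $P_j$ at the edges that are marked after time $j$ or own a dead link of layer $j$. Each remaining subtrail existed at time $j$, is $(T_j,h_j)$-dense, and owns only live links.

Replace these subtrails by Lemma 6.3(3). The lemma is applied to the maximal subtrails of $P_j$ that existed at time $j$, and these do not depend on layer $j$. Then replace each edge of $K_j$ by a uniformly random copy. This gives $P_{j+1}$. The copies of the cut edges are marked after time $j$, so the second property is preserved.

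No edge is marked after time $i$, so $P_{i+1}$ has fewer than $h_{i+1}$ edges. For the remaining graphs we only choose random copies. Each layer multiplies lengths by $O_\epsilon(1)$ and the maximum flow per edge by $O_\epsilon(1/\rho)$.

The probability that some replacement fails is polynomially small. By Markov's inequality and a union bound, with high probability at least half the flow of every path is replaced successfully. Discard the rest and rescale by at most $2$. ∎

## 7 Fully Dynamic Multicommodity Flows

Let $H$ be a $(\gamma,s,h)$-emulator with grain $g$ from Theorem 5.1 or Theorem 6.1. We maintain Corollary 3.4 on $H$. Fix a length bound $x$. When $s=\infty$, we take $x=\infty$ and omit the length budgets.

### 7.1 Routing One Batch

The next lemma is a local version of the multiplicative weights method of [GK07].

**Lemma 7.1.** *Given $k$ pairs of $\mathcal D$, one can route all but at most $16\,\mathrm{def}_x$ of them in $H$, in time $kn^{O(\epsilon)}$. The paths have length at most $\alpha sx$. Each edge carries $O(\alpha\gamma/g)$ flow and lies on $\mathrm{polylog}\,n$ paths. For Theorem 6.1, the bound on the unrouted pairs holds with high probability.*

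*Proof.* Put
$$\varphi=\gamma/g,\qquad \zeta=\frac1{12\alpha(1+\varphi)},\qquad \rho=\lceil(1+1/\varphi)\ln n\rceil .$$

**The Algorithm.** Try the guesses $\Delta=\frac1{16},\frac18,\dots$ in turn. For each guess, start with $y=0$ and perform $\rho$ rounds.

Let $Y$ be the value of $hk/\varphi+\sum_ey(e)$ at the start of a round, and let $Y'$ be its value at the end. Put $\tau=\varphi Y/\Delta$.

For each pair, make path queries with budgets $(a,h,sx)$ for $a=1,2,4,\dots$, up to the first $a\ge\tau$. Take the first path returned, and multiply $w$ by $1+\zeta$ along it. If no path is returned, *reject* the pair in this round.

Abandon the guess if a round rejects more than $4\Delta$ pairs, or if $Y'>(1+\frac{\varphi}{1+\varphi})Y$. If all rounds finish, route each pair that got a path in at least half of them. Split its flow evenly over those paths.

**Large Guesses Succeed.** Suppose $\Delta\ge\min\{k,\mathrm{def}_x\}$. Apply (E2) to a fixed optimal partial routing of all of $\mathcal D$, or take the empty flow if $\Delta\ge k$. This routes all but $\Delta$ units of our $k$ pairs in $H$. It puts at most $\varphi$ on each edge, and uses paths with at most $h$ edges and length at most $sx$.

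Let $d_i$ be the least $y$-weight of such a path for pair $i$ at the end of the round, or $\infty$ if there is none. The flow shows that
$$\sum_i\min\{d_i,\tau\}\le\varphi Y'+\Delta\tau\le2\varphi Y' .$$
Weights only grow, so the path taken for pair $i$ had $w$-weight at most $2\alpha(\min\{d_i,\tau\}+h)$. Therefore
$$Y'-Y\le2\alpha\zeta(2\varphi Y'+hk)\le6\alpha\zeta\varphi Y'=\frac{\varphi}{2(1+\varphi)}Y' .$$
This gives $Y'\le(1+\frac\varphi{1+\varphi})Y\le2Y$. Each rejected pair has $d_i>\tau$, so at most $2\varphi Y'/\tau\le4\Delta$ pairs are rejected. The guess is not abandoned.

**The Output.** The first successful guess leaves at most $8\Delta$ pairs unrouted. If $\Delta=1/16$, it leaves none. Otherwise the guess $\Delta/2$ failed, so $8\Delta<16\,\mathrm{def}_x$.

Over all rounds, $Y$ grows by a factor $O(n)$. So each edge lies on $O(\log n/\zeta)$ paths. Each path carries at most $2/\rho$ flow, for a total of $O(\alpha\varphi)$ per edge. For each guess there are at most $k\rho$ paths, each with at most $\alpha h$ edges, which gives the running time. ∎

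### 7.2 Proof of Theorems 1.3 and 1.4

**Maintaining the Routing.** Call the unrouted pairs *pending*. We keep the invariant that at most $4^{i+2}\,\mathrm{def}_x$ pairs are pending at time $i$. At time $0$, apply Lemma 7.1 to all pairs.

Consider the batch $\pi$ at time $i$. Update $H$ and drop the deleted pairs. Inserted pairs become pending. So do the pairs that have a path through a deleted edge of $H$, and their flow is removed. Let $b$ be $|\pi|$ plus the number of newly pending pairs. By Lemma 7.1, $b\le|\pi|n^{O(\epsilon)}$.

Let $p$ be the number of pending pairs before the batch, and let $C=4^{i+1}$. One update changes $\mathrm{def}_x$ by at most $1$.

- If $p\ge2Cb$, do nothing more. The new deficiency is at least $p/C-b\ge p/(2C)$, and at most $2p$ pairs are pending. So the invariant holds.
- If $p<2Cb$, apply Lemma 7.1 to all $O_\epsilon(b)$ pending pairs. This restores the invariant.

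The routing is a union of at most $t+1$ flows from Lemma 7.1. By (E1), it determines a routing in $G$ with congestion $O_\epsilon(\gamma^2)$ and paths of length at most $\alpha sx$. Each batch takes time $|\pi|n^{O(\epsilon)}$. Lemma 3.1 then gives worst-case update time $n^{O(\epsilon)}$.

**Theorem 1.3.** Use the emulator of Theorem 5.1 with $x=\infty$. Here $\gamma=O_\epsilon(1)$.

**Theorem 1.4.** Use the emulator of Theorem 6.1. Maintain one routing for each power of two $x$, up to the first that exceeds the length of every simple path. Each pair takes its flow from the smallest $x$ at which it is not pending. This multiplies the congestion by $O(\log n)$ and proves part (1).

For part (2), fix a minimum-cost routing with congestion $1$, of cost $\mathrm{OPT}\ge|\mathcal D|$. The deficiency $\mathrm{def}_x$ is at most the amount of its flow on paths longer than $x$. Summing over powers of two gives $\sum_xx\cdot\mathrm{def}_x\le2\,\mathrm{OPT}$.

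A pair that uses the bound $2x$ is pending at $x$, and there are $O_\epsilon(\mathrm{def}_x)$ such pairs. So our cost is at most
$$\alpha s\Big(|\mathcal D|+\sum_x2x\cdot O_\epsilon(\mathrm{def}_x)\Big)=O_\epsilon(\mathrm{OPT}).\qquad∎$$

## 8 Applications: Concurrent Flows and Flow Sparsifiers

**Proof of Corollary 1.5.** Some pair is disconnected exactly when adding the pairs as edges reduces the number of components of $G$. Both component counts can be maintained with connectivity queries to Theorem 3.2. So assume that $\mathrm{OPT}$ is finite.

Put $a=\lceil C\log n\rceil$ for a large constant $C$. For each power of two $u\le8N$, run Theorem 1.3 on $a$ copies of every edge. A pair of value $d$ is given $da/u$ unit copies, rounded randomly to an adjacent integer without bias. Let $X_u$ be the minimum congestion of these copies in $G$.

Scaling an optimal routing and applying a Chernoff bound on each edge gives
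$$X_u\le2(a/u)\mathrm{OPT}+O(\log n).$$
By duality, there are edge lengths of total $1$ for which the demand-weighted sum of distances is $\mathrm{OPT}$. Each distance is at most $1$. A second Chernoff bound gives
$$X_u\ge(a/2u)\mathrm{OPT}-O(\log n).$$

Output the least $u$ whose instance has no pending pair. Every $u\ge4\,\mathrm{OPT}$ qualifies, because then $X_u\le a$. Any qualifying $u$ has $X_u\le\lambda a$, and so $\mathrm{OPT}=O(\lambda u)$. ∎

**Proof of Corollary 1.6.** We need a capacitated graph that contains the terminals and has two properties. Every terminal demand feasible in $G$ must be feasible in it. Every terminal demand feasible in it must be routable in $G$ with congestion $O_\epsilon(1)$.

Remove the terminals, leaving a port at the non-terminal end of each terminal edge. Discard the components that have no port. The remaining graph $J$ is $\mathrm{vol}(J)$-exposed, so Theorem 4.1 applies.

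For each of the $\rho$ decompositions, contract every cell in $G$. Take the union of these graphs, identified at the terminals, with all capacities $1/\rho$. It has $kn^{O(\delta)}$ edges.

A feasible flow in $G$ projects to each contraction, which gives the first property. Conversely, passing through a contracted cell corresponds to using two links of its hub. By Lemma 4.2 and the bound on the average load, a feasible flow in the union can be routed in $G$ with congestion $O_\epsilon(1)$. ∎
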